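\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\innerthmname}{}
\newtheorem*{innerthm}{\innerthmname}
\newenvironment{statement}[1]
 {\renewcommand{\innerthmname}{#1}\innerthm}
 {\endinnerthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\half}{\tfrac12}
\title{Ordering Dehn Surgeries with Pseudo-Anosov Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Using the stable foliation of a pseudo-Anosov flow, which need not be coorientable, we construct left-orders on Dehn fillings. For a hyperbolic fibred knot of genus $g$ with degeneracy slope an integer $m\geq 2g$, we order every surgery of slope less than $2g-1$. In particular, if a knot has a lens space surgery then all of its non-L-space surgeries have left-orderable fundamental group, as predicted by the L-space conjecture.
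\end{abstract}

\maketitle

\section{Introduction}

Let $K\subset S^3$ be a non-trivial knot of genus $g$ with a positive L-space surgery, that is, an {\it L-space knot}. The surgery $S^3_r(K)$ is an L-space exactly when $r\geq 2g-1$ \cite{OS}. Call a 3-manifold {\it orderable} if its fundamental group is non-trivial and left-orderable. The L-space conjecture \cite{BGW} predicts that $S^3_r(K)$ is orderable for every rational $r<2g-1$. Orders on such surgeries have been obtained from $\widetilde{\mathrm{PSL}}_2\R$-representations \cite{CullerDunfield}, from circle actions with vanishing Euler class \cite{Hu, BGH}, and from monodromies whose invariant foliations are coorientable \cite{Zung, Zhao}. The last approach reaches every slope below $2g-1$ for certain knots \cite{Zhao}. Taut foliations are known in this whole range for positive braid knots \cite{Nie26}. Our aim is to obtain orders in the whole range with no assumption of coorientability or braid positivity.

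A related argument appears in \cite{Schmalian}. Remove the singular orbits of a pseudo-Anosov flow to obtain a cusped manifold $N$. A character $\varepsilon:\pi_1(N)\to\{\pm1\}$ records whether the stable foliation is coorientable. In the double cover which kills $\varepsilon$, the foliation extends over all Dehn fillings that avoid the degeneracy slopes, and this can be played against known L-space fillings. We want a conclusion about the fillings of $N$ itself, so in place of killing $\varepsilon$ we lift it to $\Z$.

We do this for {\it fully punctured bundles}, defined below. Each peripheral subgroup of such a bundle has a homomorphism $j$ to $\Z$, and $|j(\alpha)|$ is the number of prongs of the core orbit after filling along $\alpha$.

\begin{proposition}\label{general}
Let $N$ be a fully punctured bundle with peripheral subgroups $P_1,\ldots,P_c$ and slopes $\alpha_i\in P_i$. Suppose that a homomorphism $\rho:\pi_1(N)\to\Z$ satisfies $(-1)^\rho=\varepsilon$ and, for each $i$:
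\begin{itemize}
\item[(i)] $|\rho(\alpha_i)|<|j(\alpha_i)|$;
\item[(ii)] if $\rho(\alpha_i)=0$, then no $\gamma\in P_i$ has $j(\gamma)=2$ and $\rho(\gamma)=0$.
\end{itemize}
Then $N(\alpha_1,\ldots,\alpha_c)$ is orderable.
\end{proposition}

For a knot in a homology sphere there is a natural supply of lifts $\rho$, and the criterion becomes a congruence:

\begin{proposition}\label{knots}
Let $K$ be a hyperbolic fibred knot of genus $g$ in an integer homology sphere. Suppose that its monodromy has $m$ prongs at the boundary and fractional Dehn twist coefficient $k/m$. If some integer strictly between $0$ and $pk-qm$ is congruent to $-(2g-1)q$ modulo $p$, then $p/q$-surgery on $K$ is orderable.
\end{proposition}

In $S^3$ we always have $|k|\leq 1$, since $S^3$ contains no essential lamination \cite{GO}. L-space knots are fibred \cite{Ni} and support the tight contact structure \cite{Hedden}, so the hyperbolic ones have $k>0$ \cite{HKM}. The next theorem therefore applies to every hyperbolic L-space knot, and $m$ is then its degeneracy slope.

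\begin{theorem}\label{main}
Let $K\subset S^3$ be a hyperbolic fibred knot of genus $g$ with fractional Dehn twist coefficient $1/m>0$.
\begin{itemize}
\item[(a)] If $m\geq 2g$, then $S^3_r(K)$ is orderable for every rational $r<2g-1$.
\item[(b)] If $m\leq 2g-2$, then $S^3_r(K)$ is orderable for every rational $r>2g-1$.
\item[(c)] In all cases $S^3_r(K)$ is orderable for every rational $r<m/2$.
\end{itemize}
\end{theorem}

A lens space surgery forces case (a). This proves the prediction for all knots with such a surgery, independently of the Berge conjecture:

\begin{theorem}\label{lens}
If a non-trivial knot in $S^3$ has a lens space surgery, then each of its non-L-space surgeries is orderable.
\end{theorem}

We do not prove the prediction for every L-space knot, because we do not know that $m\geq 2g$ always holds and we do not treat general satellites. However, by (b), a hyperbolic L-space knot with $m\leq 2g-2$ would contradict the L-space conjecture at every rational slope above $2g-1$. So, apart from the single value $m=2g-1$, one non-orderable surgery above $2g-1$ makes every surgery below $2g-1$ orderable.

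\section{Acknowledgements}

The plan of carrying the stable foliation into Dehn fillings, with $\varepsilon$ as the obstruction, appears in work of Schmalian \cite{Schmalian}. It rests on Gabai's filling by monkey saddles. Changing the cyclic order of the prongs at a singular orbit is the ``flipping'' of Calegari and Dunfield \cite{CD}, extended to ``recalibration'' by Boyer, Gordon and Hu \cite{BGH}. That is the closest precursor of our construction. It keeps the prongs distinct, which is an arithmetic constraint on the slope, whereas we allow prongs to coincide. Gluing branches of a leaf space to obtain an order appears in the coorientable case in work of Zung \cite{Zung}.

\section{Definitions}

We first describe the bundles, and then the ordered set on which their fundamental groups will act.

A {\it fully punctured bundle} $N$ is the mapping torus of an orientation-preserving pseudo-Anosov homeomorphism of an oriented punctured surface, all of whose singularities are punctures. Let $S$ be the universal cover of this surface. It is a plane with a flat structure, in which the invariant foliations are horizontal and vertical. The {\it height} of a point is the second coordinate of a fixed developing map $S\to\R^2$. The group $G=\pi_1(N)$ acts on $S$ by the lifts of the powers of the monodromy. Each $\gamma\in G$ is affine, with linear part
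\[
\varepsilon(\gamma)\begin{pmatrix}\sigma(\gamma)^{-1}&0\\0&\sigma(\gamma)\end{pmatrix},\qquad \varepsilon(\gamma)=\pm1,\quad \sigma(\gamma)>0.
\]
Thus $G$ acts on heights by affine maps $y\mapsto\gamma y$ of slope $\varepsilon(\gamma)\sigma(\gamma)$. The kernel of $\sigma$ is the fibre group.

A {\it puncture} of $S$ is a point $v$ added by metric completion. It has a height $y_v$, its cone angle is infinite, and its stabiliser $P_v\cong\Z^2$ is a peripheral subgroup. A {\it prong} is a horizontal or vertical leaf issuing from a puncture. We measure all angles anticlockwise and in units of $\pi$. Label the rays at $v$ by angles in $\R$ which agree modulo $2$ with their developed directions. Horizontal prongs then have angles in $\Z$. Vertical prongs have angles in $\Z+\half$, and we call these angles {\it vertical}.

An element $\gamma\in P_v$ adds an integer $j(\gamma)$ to the angle of every prong at $v$. This defines a homomorphism $j:P_v\to\Z$ with $(-1)^j=\varepsilon$. A loop in the fibre around an $n$-pronged puncture has $|j|=n$. The kernel of $j$ is generated by the {\it degeneracy slope} $\delta$, and $\sigma(\delta)\neq1$. In the setting of Proposition \ref{knots}, with meridian $\mu$ and longitude $\lambda$, the degeneracy slope is $m/k$ and
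\[
|j(p\mu+q\lambda)|=|pk-qm|.
\]

We use four standard facts.
\begin{itemize}
\item[(F1)] No horizontal or vertical leaf has a puncture at both ends.
\item[(F2)] Let $Z_R\subset S$ be the union of the initial segments of length $R$ of all vertical prongs. A horizontal segment of finite length, possibly ending at a puncture, meets $Z_R$ in a finite set. Sufficiently near a puncture $v$, the set $Z_R$ consists only of prongs of $v$. Both statements hold because $Z_R$ is the preimage of finitely many compact vertical arcs in the closed surface.
\item[(F3)] If $|j(\alpha_i)|\geq2$ for all $i$, then $N(\alpha_1,\ldots,\alpha_c)$ carries a pseudo-Anosov flow and an essential lamination. Hence it is irreducible and has infinite fundamental group \cite{Fried, GO}.
\item[(F4)] A closed orientable irreducible 3-manifold is orderable if its fundamental group has a non-trivial left-orderable quotient \cite[Theorem 1.1]{BRW}. This applies when the group has a non-trivial order-preserving action on a totally ordered set.
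\end{itemize}

A {\it tail} is a finite, possibly empty, sequence $w=((l_1,t_1),\ldots,(l_n,t_n))$ of pairs of real numbers with $l_i>0$ and $0<|t_i|<1$, in which $t_n$ is irrational and the other $t_i$ are rational. For $s>0$, let $sw$ be the tail obtained by multiplying each $l_i$ by $s$. A {\it word} is a pair $(t,w)$, where $t\in\R$ and $w$ is a tail which is empty exactly when $t$ is irrational. One should picture a broken path which sets off at angle $t$, travels a distance $l_1$, turns by $t_1$, and so on.

Order the set $W$ of words first by $t$. If two distinct words have the same $t$, then neither tail is a prefix of the other. In that case compare the first pairs $(l_i,t_i)$ at which they differ, using the lexicographic order on $(\operatorname{sgn}(t_i)/l_i,\ t_i)$. This is a total order, and the comparison of tails is unchanged by $w\mapsto sw$.

Let $L$ be the set of triples $(y,t,w)$, where $y\in\R$ and $(t,w)$ is a word with $t$ not vertical. This is a broken path leaving a vertical line. We call $y$ its {\it height}, and the number of pairs in $w$ its {\it length}. Write $[t]$ for the integer nearest to $t$, and order $L$ lexicographically by
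\[
\big([t],\ (-1)^{[t]}y,\ (t,w)\big).
\]
If $(-1)^\rho=\varepsilon$, then $G$ acts on $L$ by the order-preserving maps
\[
\gamma\cdot(y,t,w)=(\gamma y,\ t+\rho(\gamma),\ \sigma(\gamma)w).
\]

A puncture $v$ gives a bijection $W\to L$, which we call {\it polar coordinates at $v$}:
\[
(t,w)\longmapsto
\begin{cases}
(y_v,\ t,\ w)&\text{if $t$ is not vertical,}\\
(y_v\pm l_1,\ t+t_1,\ w')&\text{if $t\equiv\pm\half \bmod 2$.}
\end{cases}
\]
Here $w'$ is $w$ with its first pair removed. This bijection preserves order. Indeed, fix an integer $n$. The words whose images have angle within $\half$ of $n$ are, in increasing order:
\begin{itemize}
\item[-] those with $t=n-\half$ and $t_1>0$, by decreasing $l_1$;
\item[-] those with $|t-n|<\half$;
\item[-] those with $t=n+\half$ and $t_1<0$, by increasing $l_1$.
\end{itemize}
Along this list $(-1)^ny$ is non-decreasing, and ties are broken in the same way in $W$ and in $L$. In polar coordinates at $v$, an element $\gamma\in P_v$ acts by $(t,w)\mapsto(t+\rho(\gamma),\sigma(\gamma)w)$.

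\section{Proof of Theorems}

Let $N$, $\alpha_i$ and $\rho$ be as in Proposition \ref{general}. The slopes $\alpha_i$ need not act trivially on $L$. To correct this, we reglue the bundle $S\times L$ along every vertical prong. We first construct the gluing maps, and then show that their infinite compositions make sense.

\begin{lemma}\label{local}
Let $v$ be a puncture, with filling slope $\alpha\in P_v$. There are order-preserving bijections $\Phi_i:L\to W$ for $i\in\Z$, and an action $\gamma\mapsto\bar\gamma$ of $P_v$ on $W$, such that
\[
\Phi_{i+j(\gamma)}\circ\gamma=\bar\gamma\circ\Phi_i,\qquad \bar\alpha=\mathrm{id},\qquad\bar\delta\neq\mathrm{id}.
\]
For the vertical prong $e$ of angle $a$ at $v$, put $\Psi_e=\Phi_{a+1/2}^{-1}\circ\Phi_{a-1/2}$. Call an element of $L$ {\it near} if its height lies strictly on the same side of $y_v$ as $e$, and {\it far} if it lies strictly on the other side. Then each of $\Psi_e$ and $\Psi_e^{-1}$:
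\begin{itemize}
\item[(1)] fixes every near element;
\item[(2)] sends every far element to an element of height $y_v$;
\item[(3)] sends every element of height $y_v$ to an element of height $y_v$, or to a far element of smaller length.
\end{itemize}
\end{lemma}

{\it Proof}: Put $\beta=-\rho(\alpha)/j(\alpha)$, so that $|\beta|<1$ by (i). Define $\kappa>0$ by $\sigma(\alpha)\kappa^{j(\alpha)}=1$. Set
\[
\bar\gamma(t,w)=\big(t+\rho(\gamma)+\beta j(\gamma),\ \sigma(\gamma)\kappa^{j(\gamma)}w\big).
\]
Then $\bar\alpha$ is the identity, while $\bar\delta$ rescales tails by $\sigma(\delta)\neq1$.

Consider the pairs $(a,t)$ of vertical angles with $a\equiv t \bmod 2$. Since $j\equiv\rho\bmod 2$, the group $P_v$ acts on these pairs by adding $(j(\gamma),\rho(\gamma))$. If $\beta\neq0$, let $\eta$ be the zero function on pairs. If $\beta=0$, let $\eta$ be a $P_v$-invariant function taking distinct rational values in $(0,1)$ on distinct orbits. Put
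\[
x(a,t)=t+\beta a+\eta(a,t).
\]
In both cases, using (ii) in the second, we have
\begin{equation}\label{distinct}
x(a+2,t)\neq x(a,t).
\end{equation}

Fix $i\in\Z$. Each vertical $t$ is congruent modulo $2$ to exactly one $a\in\{i-\half,i+\half\}$. For this $a$, set
\[
f_i(t)=x(a,t),\qquad s_i(t)=\kappa^a.
\]
Extend $f_i$ linearly between consecutive vertical angles, and set $s_i(t)=\kappa^i$ when $t$ is not vertical. Between consecutive vertical angles, $f_i$ increases by $1\pm\beta$ if $\beta\neq0$, and by a number in $(0,2)$ if $\beta=0$. Also $f_i(t)-t$ is bounded. So $f_i$ is an increasing homeomorphism of $\R$, and it preserves the rationals and the irrationals. Hence, in polar coordinates at $v$, the formula
\[
\Phi_i(t,w)=(f_i(t),\ s_i(t)w)
\]
defines an order-preserving bijection. The required equivariance follows from
\[
f_{i+j(\gamma)}(t+\rho(\gamma))=f_i(t)+\rho(\gamma)+\beta j(\gamma),\qquad
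s_{i+j(\gamma)}(t+\rho(\gamma))=\kappa^{j(\gamma)}s_i(t).
\]

Now let $e$ have angle $a$. In polar coordinates, $\Psi_e$ changes the initial angle by $f=f_{a+1/2}^{-1}\circ f_{a-1/2}$ and rescales the tail.

The near elements are those with $t\equiv a\bmod 2$. For such $t$ we have $f_{a\pm1/2}(t)=x(a,t)$ and $s_{a\pm1/2}(t)=\kappa^a$. This gives (1).

The far elements are those with $t\equiv a+1\bmod2$. For such $t$, the numbers $f_{a-1/2}(t)=x(a-1,t)$ and $f_{a+1/2}(t)=x(a+1,t)$ differ by \eqref{distinct}. Thus $f$ moves $t$, while it fixes $t\pm1$. So neither $f(t)$ nor $f^{-1}(t)$ is vertical, which gives (2).

The elements of height $y_v$ are those with $t$ not vertical. If the new angle is not vertical, the height is unchanged. Otherwise the image is far, by (1), and its length is smaller by one. This gives (3). $\square$

Informally, the lemma places consecutive vertical prongs at an angle $1+\beta$ from each other. Taking $\beta=0$ and $\eta=0$ would make them point alternately in two opposite directions, as in a monkey saddle. Condition \eqref{distinct} rules this out, and it is what makes the compositions below converge.

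Apply Lemma \ref{local} to one puncture in each $G$-orbit. For $\gamma\in P_v$ we have $\Psi_{\gamma e}=\gamma\Psi_e\gamma^{-1}$. The same formula therefore defines $\Psi_e$ consistently for every vertical prong of $S$, and (1)--(3) hold for all of them.

Call a point of $S$ {\it regular} if it lies on no vertical prong. The vertical prongs are distinct leaves of a non-singular foliation of the plane $S$, so they are disjoint properly embedded lines. Coorient each of them anticlockwise about its puncture. Let $E$ be a finite set of vertical prongs and let $z,z'$ be regular. Define $T^E_{z,z'}:L\to L$ by applying, in order from $z$ to $z'$, the map $\Psi_e^{\pm1}$ for each $e\in E$ separating $z$ from $z'$. The sign is that of the crossing. Since the graph dual to $E$ is a tree,
\begin{equation}\label{cocycle}
T^E_{z',z''}\circ T^E_{z,z'}=T^E_{z,z''},\qquad\text{and also}\qquad T^{\gamma E}_{\gamma z,\gamma z'}=\gamma\circ T^E_{z,z'}\circ\gamma^{-1}.
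\end{equation}

\begin{lemma}\label{converge}
Let $I$ be a horizontal segment of finite length which starts at a regular point $z$ and ends at a regular point or a puncture. Let $\xi\in L$. There is a finite set $E_0$ of vertical prongs crossing $I$ such that $T^E_{z,z'}(\xi)=T^{E_0}_{z,z'}(\xi)$ for all finite $E\supset E_0$ and all regular $z'\in I$.
\end{lemma}

{\it Proof}: Let $I$ have height $y_0$. If $\xi$ has height $y_0$, then it is near for every prong crossing $I$, and we take $E_0=\emptyset$. By symmetry we may assume that $\xi$ has height greater than $y_0$.

We move along $I$ carrying an element of $L$, initially $\xi$. Suppose that the current element has height $y>y_0$. It is near for every prong crossing $I$, except those whose puncture has height in $(y_0,y]$. By (F2) there are finitely many of these. If none lies ahead, stop. Otherwise move to the next one, $e$, and apply $\Psi_e^{\pm1}$. Call this step an {\it event}. By (2) and (3) the new element again has height greater than $y_0$. It suffices to show that there are finitely many events. Their prongs then form $E_0$, since every other prong fixes the element carried across it.

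Say that an event at a prong of $v$ {\it traps} if the new element has height $y_v$. An event which does not trap reduces the length. So after finitely many events the process either stops or traps.

Suppose that an event at a prong of $v$ traps, and that the next event is at a prong of $v'$. Then $y_{v'}\leq y_v$. No prong crossing $I$ between these two has its puncture at a height in $(y_0,y_v]$. So the open subsegment between them can be slid vertically, within $S$, up to height $y_v$. If $y_{v'}=y_v$, the result is a horizontal leaf from $v$ to $v'$, contradicting (F1). Hence $y_{v'}<y_v$. The current element is therefore far for the prong of $v'$, and by (2) this event traps as well.

Thus, from the first trapping event onwards, the heights of the punctures strictly decrease and stay above $y_0$. By (F2) there are only finitely many such events. $\square$

We can now prove the results of the introduction.

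\begin{statement}{Proposition 1}
If a homomorphism $\rho$ with $(-1)^\rho=\varepsilon$ satisfies (i) and (ii) at every cusp of a fully punctured bundle $N$, then $N(\alpha_1,\ldots,\alpha_c)$ is orderable.
\end{statement}

{\it Proof}: Any two regular points $z,z'$ are joined by a finite path of horizontal and vertical segments with regular corners. The vertical segments cross no vertical prongs. By Lemma \ref{converge} and \eqref{cocycle}, for each $\xi\in L$ the element $T^E_{z,z'}(\xi)$ is the same for all sufficiently large finite $E$. Call it $T_{z,z'}(\xi)$. The maps $T_{z,z'}$ preserve order and inherit both identities in \eqref{cocycle}. In particular they are bijections.

Let $X$ be the set of functions $\omega$ from the regular points to $L$ which satisfy $\omega(z')=T_{z,z'}(\omega(z))$ for all $z,z'$. Evaluation at a regular point is a bijection $X\to L$, and the order it induces on $X$ does not depend on the point. The group $G$ acts on $X$, preserving order, by
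\[
(\gamma\omega)(\gamma z)=\gamma\cdot\omega(z).
\]

Let $v$ be one of the chosen punctures and let $\omega\in X$. By Lemma \ref{converge}, $\omega(z)$ is eventually constant as the regular point $z$ tends to $v$ along the horizontal prong of angle $i$. Call this value $\omega_i$.

Let $e$ be the prong of angle $i+\half$. We claim that $\omega_{i+1}=\Psi_e(\omega_i)$. Choose $R$ so that the heights of $\omega_i$ and $\Psi_e(\omega_i)$ are within $R$ of $y_v$. Consider a small half-disc at $v$ between the angles $i$ and $i+1$. By (F2), every vertical prong other than $e$ which meets it has its puncture at a height differing from $y_v$ by more than $R$. By (1), the maps of all these prongs fix both $\omega_i$ and $\Psi_e(\omega_i)$. Transporting across the half-disc proves the claim.

It follows that $\bar\omega=\Phi_i(\omega_i)\in W$ is independent of $i$. The map $\omega\mapsto\bar\omega$ is injective, since two elements of $X$ which agree at one point are equal. It is also surjective. Indeed, by (F2) and (1), any given $\xi\in L$ is fixed by the maps of all prongs crossing the horizontal prong of angle $0$ close enough to $v$, so $\xi=\omega_0$ for some $\omega$.

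For $\gamma\in P_v$ we have $(\gamma\omega)_{i+j(\gamma)}=\gamma\cdot\omega_i$. By Lemma \ref{local} this gives $\overline{\gamma\omega}=\bar\gamma(\bar\omega)$. Hence the filling slope at $v$ acts trivially on $X$, and the degeneracy slope does not. So the action descends to a non-trivial action of $\pi_1(N(\alpha_1,\ldots,\alpha_c))$.

Finally, $\rho(\alpha_i)\equiv j(\alpha_i)\bmod2$, so (i) implies $|j(\alpha_i)|\geq2$. The filling is irreducible by (F3), and therefore orderable by (F4). $\square$

\begin{statement}{Proposition 2}
Let $K$ be a hyperbolic fibred knot of genus $g$ in an integer homology sphere, with $m$ boundary prongs and fractional Dehn twist coefficient $k/m$. If an integer strictly between $0$ and $pk-qm$ is congruent to $-(2g-1)q$ modulo $p$, then $p/q$-surgery on $K$ is orderable.
\end{statement}

{\it Proof}: Let $M$ be the knot complement and $Y$ the surgered manifold. Removing the singular orbits of the suspension flow from $M$ gives a fully punctured bundle $N$. We recover $Y$ by filling these orbits along their meridians, and the cusp of $K$ along $\alpha=p\mu+q\lambda$.

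As $H^2(M;\Z)=0$, we may trivialise the oriented plane bundle tangent to the fibres of $M$. The horizontal line field then becomes a map $N\to\R P^1$. Let $\rho_0(\gamma)$ be minus the degree of this map on $\gamma$. The degree is odd exactly when the line field is reversed along $\gamma$, so $(-1)^{\rho_0}=\varepsilon$.

An $n$-pronged singularity has index $1-n/2$, so $\rho_0$ takes the value $n-2$ on an anticlockwise loop around it. In the punctured fibre, $\lambda$ is homologous to the sum of these loops over the interior singularities. The Euler--Poincar\'e formula $(m-2)+\sum(n-2)=4g-4$ now gives
\[
\rho_0(\lambda)=4g-2-m.
\]
Also $\rho_0(\mu)\equiv j(\mu)\equiv k\bmod 2$.

Put $J=pk-qm$, and write the given integer as $b=pu-(2g-1)q$ with $u\in\Z$. Add to $\rho_0$ an even multiple of the linking number with $K$, to obtain $\rho$ with $\rho(\mu)=k-2u$. This does not change the values on loops in the fibre. On the meridian of an $n$-pronged singular orbit we have $0<|\rho|=n-2<n=|j|$, so (i) and (ii) hold there. At the cusp of $K$ we have $|j(\alpha)|=|J|$ and
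\[
\rho(\alpha)=p(k-2u)+q(4g-2-m)=J-2b.
\]
Since $b$ lies strictly between $0$ and $J$, condition (i) holds.

Suppose that $\rho(\alpha)=0$. If $\rho$ does not vanish on the whole peripheral subgroup of $K$, then its kernel there is generated by $\alpha$, so (ii) holds unless $|J|=2$. Thus Proposition \ref{general} applies except in two cases, which we treat directly.

{\it Case 1: $\rho(\alpha)=0$ and $|J|=2$.} Here we use a known argument, compare \cite{BH, Hu, BGH}. By (F3) the suspension flow gives a pseudo-Anosov flow on $Y$, and the core of the surgery is a regular orbit. The group $\pi_1(Y)$ acts faithfully on the ideal circle of the orbit space \cite{CD, Fenley}. The Euler class of this action is that of the normal bundle of the flow \cite{BH, BGH}. Over $M$ we have trivialised this bundle. The horizontal line field has degree zero along $\alpha$ in our trivialisation, and it extends without singularities over a meridian disc of the core. So the trivialisation extends over $Y$. The Euler class therefore vanishes, the action lifts to $\R$, and $Y$ is orderable.

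{\it Case 2: $\rho(\mu)=\rho(\lambda)=0$.} Then $m=4g-2$, so there are no interior singularities. Since $\mu$ generates $H_1(M)$, both $\rho$ and $\varepsilon$ are trivial. So the invariant foliations are orientable and the monodromy preserves their orientations. For a one-cusped bundle of this kind, every filling other than the degeneracy slope is orderable by \cite[Theorem 1]{Zung}. As $J\neq0$, this includes $Y$. $\square$

Case 2 requires $k$ to be even, so it does not arise in Theorem \ref{main}. In part (a) of that theorem, Case 1 arises only for $m=2g$ and $r=2g-2$.

{\it Proof of Theorem \ref{main}}: Here $k=1$. Write $r=p/q$ with $q>0$, and put $J=p-qm$ and $b=p-(2g-1)q$. In case (a) we have $J<b<0$, and in case (b) we have $0<b<J$. Both follow from Proposition \ref{knots}.

For (c), the inequality $r<m/2$ gives $|J|>|p|$. If $p\neq0$, the integers strictly between $0$ and $J$ therefore represent every residue modulo $p$, and Proposition \ref{knots} applies again. The $0$-surgery is an irreducible surface bundle, so it is orderable by (F4). $\square$

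{\it Proof of Theorem \ref{lens}}: After mirroring, we may assume that the lens space slope is positive. Then $K$ is an L-space knot, and its non-L-space surgeries are those with $r<2g-1$.

Suppose that $K$ is hyperbolic. As noted in the introduction, it is fibred with $k=1$. The lens space slope is an integer $p\geq2$ \cite{CGLS}. A lens space has finite fundamental group, so $|p-m|\leq1$ by (F3). Greene \cite[Theorem 1.4]{Greene} proved that
\[
2g-1\leq p-2\sqrt{(4p+1)/5}
\]
for every integral lens space surgery on a non-trivial knot, except $5$-surgery on the right-handed trefoil. Hence $p\geq2g+2$ and $m\geq2g+1$. Theorem \ref{main}(a) applies.

If $K$ is not hyperbolic, then it is a torus knot or a cable of a torus knot, and its cabling slope exceeds $2g-1$ \cite{BL}. The surgeries with $r<2g-1$ are then irreducible graph manifolds. Such a manifold is orderable whenever it is not an L-space \cite{BC, HRRW}. $\square$

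\section{More Examples}

The table records the slopes that Theorem \ref{main} orders in each range of $m$. The Euler--Poincar\'e formula gives $m\leq4g-2$.

\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c||c|c|c|}
\hline
Degeneracy slope & $m\leq 2g-2$ & $m=2g-1$ & $2g\leq m\leq 4g-2$\\
\hline
Orderable slopes & $r<m/2$ and $r>2g-1$ & $r<m/2$ & $r<2g-1$\\
\hline
\end{tabular}
\end{center}

The last column is sharp. The pretzel knot $P(-2,3,7)$ has $g=5$ and $m=18$. It is a $(1,1)$-knot, and no L-space surgery on a $(1,1)$-knot in $S^3$ is orderable \cite{Nie21}. So its orderable surgeries are exactly those with $r<9$.

The first column can be read as an obstruction, in the manner of \cite{Schmalian}: one non-orderable surgery of slope greater than $2g-1$ forces $m\geq2g-1$. This applies to all hyperbolic $(1,1)$ L-space knots. It also applies to any hyperbolic knot for which a surgery of slope greater than $2g-1$ is the double branched cover of a non-split alternating link, since these covers are non-orderable L-spaces \cite{BGW}. For each such knot, either every non-L-space surgery is orderable or the degeneracy slope equals $2g-1$. We do not know whether a hyperbolic L-space knot can have degeneracy slope $2g-1$.

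\end{document}
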